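\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\rr}{\mathfrak r}
\newcommand{\vv}{\mathfrak v}
\newcommand{\n}{\mathbf n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The optimal rate in quotients of $\SL_4(\R)$]{Horospheres of $\SO(2,2)$ and $\SO(3,1)$: the optimal rate of equidistribution in quotients of $\SL_4(\R)$}
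\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best exponent in the effective equidistribution of expanding horospheres of $\SO(2,2)$ and $\SO(3,1)$ in quotients of $\SL_4(\R)$, for $s$-H\"older test functions with $0<s\le1/2$. If the expansion is $T\ge R^{13}$ and the initial point is not within $R^2T^{-2}$ of a periodic orbit of volume at most $R$, then the error is $O(R^{-s/9+\epsilon})$. Neither the exponent $s/9$ nor the power $T^{-2}$ can be improved.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{part}{-1}

\part{Introduction}
\section{Introduction}

Ratner's theorems \cite{Rat91} describe how every orbit of a unipotent group is distributed in a homogeneous space of finite volume. From them Shah \cite{Sha96} derived the limiting distribution of expanding translates of such orbits. For orthogonal groups acting on the space of lattices, these results govern the values of indefinite quadratic forms at integer points \cite{EMM98}. They come with no rate.

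A polynomial rate for periodic orbits of semisimple groups was found by Einsiedler, Margulis and Venkatesh \cite{EMV09}. For non-horospherical unipotent orbits through an arbitrary point of a semisimple quotient, the first polynomial rates are due to Lindenstrauss, Mohammadi, Wang and Yang \cite{LM23,LMW22,Yan25,LMWY25}, in absolute rank two. Lin treated $\SO(2,2)$ and $\SO(3,1)$ in $\SL_4(\R)$ \cite{Lin25a}, and then a large class of maximal semisimple subgroups \cite{Lin25b}. A theorem for products of $\SL_2$ factors is announced in \cite{LMY26}. In these works the rate is an unspecified small power. We return to the setting of \cite{Lin25a} and find the correct power.

Let $G=\SL_4(\R)$, let $Q$ be $x_2x_3-x_1x_4$ or $x_2^2+x_3^2-2x_1x_4$, and put $H=\SO(Q)^\circ$. Let $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in the first case and $J=I_2$ in the second. For $z\in\R^2$ put $q(z)=\frac12z^tJz$ and
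\[
a_t=\diag(e^t,1,1,e^{-t}),\qquad
u_z=\begin{pmatrix}1&z^t&q(z)\\0&I_2&Jz\\0&0&1\end{pmatrix}.
\]
Then $U=\{u_z\}$ is the subgroup of $H$ expanded by $a_t$. Let $\Gamma<G$ be a lattice, $X=G/\Gamma$, and $\mu_X$ the invariant probability measure. A right invariant Riemannian metric on $G$ defines a distance $d_X$, volumes of periodic $H$-orbits, and the injectivity radius $\inj(x)$, which we cap at $1$. Write
\begin{gather*}
\|\phi\|_{C^s}=\sup|\phi|+\sup_{x\ne y}\frac{|\phi(x)-\phi(y)|}{d_X(x,y)^s},\\
\Delta_T(\phi,x_0)=\Bigl|\int_{[0,1]^2}\phi(a_{\log T}u_zx_0)\,dz-\int_X\phi\,d\mu_X\Bigr|.
\end{gather*}

Lin's theorem \cite[Theorem 1.1]{Lin25a} provides $A_1>A_2\ge1$ and $\kappa>0$, depending on $X$, for which the following dichotomy holds when $R$ is large and $T\ge R^{A_1}$. Either $\Delta_T(\phi,x_0)$ is at most $R^{-\kappa}$ times a Sobolev norm of $\phi$, or $x_0$ is within $T^{-1/A_2}$ of a periodic orbit of volume at most $R$. We prove the following.

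\begin{theorem}\label{main}
For every $\epsilon>0$ there is $C=C(X,\epsilon)$ such that, whenever $x_0\in X$, $R\ge1$ and $T\ge R^{13}$, one of the following two statements holds.
\begin{enumerate}
\item For all $0<s\le\frac12$ and all $\phi$ with $\|\phi\|_{C^s}<\infty$,
\[
\Delta_T(\phi,x_0)\le C\inj(x_0)^{-1}\|\phi\|_{C^s}R^{-s/9+\epsilon}.
\]
\item Some periodic orbit $Y$ of $H$ has $\vol(Y)\le R$ and $d_X(x_0,Y)\le R^2T^{-2}$.
\end{enumerate}
\end{theorem}

Thus Lin's dichotomy holds for every lattice with $A_1=13$, $A_2=13/24$ and any $\kappa<1/18$. Both $s/9$ and $T^{-2}$ are optimal.

\begin{proposition}\label{sharp}
Suppose that $X$ contains a periodic $H$-orbit, as it does for $\Gamma=\SL_4(\Z)$.
\begin{enumerate}
\item Let $0<s\le\frac12$. There are arbitrarily large $R$, points $x_0$ in a fixed compact set, and functions with $\|\phi\|_{C^s}\le2$, such that for all large $T$ alternative (2) fails and $\Delta_T(\phi,x_0)\gg R^{-s/9}$.
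\item There are $\phi\in C_c^\infty(X)$ and points $x_T$ in a fixed compact set with $\Delta_T(\phi,x_T)\gg1$, such that for fixed $R$ and large $T$ every periodic orbit of volume at most $R$ is at distance $\gg T^{-2}$ from $x_T$.
\end{enumerate}
\end{proposition}

The estimate is also uniform in congruence covers.

\begin{theorem}\label{tower}
Let $\Gamma$ be a congruence subgroup of index $I$ in $\SL_4(\Z)$. Then Theorem~\ref{main} holds for $s=\frac12$ with $C=C(\epsilon)I^{1/18}$, if $\inj(x_0)$ is measured in $G/\SL_4(\Z)$.
\end{theorem}

\begin{remark}
If $d_X(x_0,Y)\gg\vol(Y)^{-24}$ for all periodic $Y$, we obtain $\Delta_T(\phi,x_0)\ll_{x_0}\|\phi\|_{C^{1/2}}T^{-1/234+\epsilon}$. The best power of $T$ in alternative (2) already appears, for other groups, in \cite{LMW22,LMY26}.
\end{remark}

\begin{remark}
We do not claim that the exponent $13$, or the power of $R$ in alternative (2), is optimal. We do not know whether the rate $R^{-s/9}$ persists for $s>1/2$.
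\end{remark}

The earlier proofs create a small transverse dimension and then raise it in many steps by projection theorems. The projection theorem of \cite{GGW24}, used in \cite{LMWY25,Lin25a}, rests on decoupling. We apply decoupling directly to the test function. There are three phases.
\begin{enumerate}
\item A closing lemma shows that after time $3\log R$ the orbit occupies at least $R$ separated sheets. It uses an identity between traces.
\item The average of $\phi$ over the remaining time keeps half a derivative in $L^{18}(X)$.
\item H\"older's inequality combines these facts, much as Vinogradov's method turns a mean value estimate into a bound for a single Weyl sum.
\end{enumerate}
The exponent $18$ is critical for a quartic surface attached to $\g/\h$, and $\frac12=\dim(\g/\h)/18$. The main difficulty comes from frequencies that miss the most expanded direction. They see a cubic surface, which yields just enough to avoid a loss and gives no gain. We recover a gain by an extra average along the most expanded direction. Parts~1 and~2 carry out the first two phases and do not depend on each other. Part~3 joins them.

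\section{Notations and Preliminaries}

\subsection{Constants and balls}
Throughout, $p=18$. Implied constants may depend on $X$ and $\epsilon$, and $c>0$ denotes a sufficiently small constant. We write $\E$ for a normalized average; $\E_z$ is taken over $[0,1]^2$. Let $|\cdot|$ be the Euclidean norm on matrices. We use the metric it induces, since another choice only changes $R$ by a constant factor. The balls about the identity in $G$ and $H$ are $B_r$ and $B_r^H$.

\subsection{Lie algebras and polynomials}
Let $A^*$ be the adjoint of a matrix with respect to $Q$. Then $\g=\h\oplus\rr$, where $\rr$ consists of the traceless matrices with $A^*=A$. It is irreducible under $H$ and has dimension $9$. Let $\g_j,\h_j,\rr_j$ be the subspaces on which $\Ad(a_t)=e^{jt}$. We have $\h_1=\mathrm{Lie}(U)$ and $\g_2=\rr_2=\R\n$, where $\n=E_{14}$. The group $N=\{n_y=e^{y\n}\}$ commutes with $U$. For small $w_1,w_2\in\rr$, the Baker--Campbell--Hausdorff formula gives
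\begin{equation}\label{bch}
e^{w_1}e^{-w_2}=he^{w},\qquad h\in H,\quad w\in\rr,\quad|w|\asymp|w_1-w_2|.
\end{equation}

For $w\in\rr$ put $f_w(z)=(u_zwu_z^{-1})_{14}$. This is a quadratic form in $(1,z_1,z_2,q(z))$, and $w\mapsto f_w$ is an isomorphism of $\rr$ onto
\[
\mathcal P=\mathrm{span}\{1,\ z_1,z_2,\ z_1^2,z_1z_2,z_2^2,\ z_1q,z_2q,\ q^2\}.
\]
It carries $\rr_j$ to the forms of degree $2-j$, and $\Ad(u_z)$ to translation by $z$.

\subsection{Sublevel sets}
By \cite{BG73}, a nonzero polynomial map $f$ of degree at most $d$ satisfies
\begin{equation}\label{remez}
\mathrm{Leb}\{z\in[0,1]^2:|f(z)|\le\rho\sup\nolimits_{[0,1]^2}|f|\}\ll_d\rho^{1/d}.
\end{equation}
For $f=c_0+c_1z_1+c_2z_2+c_3q$ with unit coefficient vector, the bound improves to $\rho^{1-\epsilon}$ on any bounded set. Indeed, if $c_3$ is small, then $|f|$ or $|\nabla f|$ is bounded below. Otherwise $f/c_3$ is a translate of $q$ plus a constant. Hence $\E_z|f|^{-\lambda}\ll_\lambda1$ for $\lambda<1$. Using this in $z$ and then in $z'$, we get for $|A|=1$
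\begin{equation}\label{bilinear}
\mathrm{Leb}\{(z,z')\in[0,1]^4:|(u_zAu_{z'}^{-1})_{14}|\le\rho\}\ll\rho^{1-\epsilon}.
\end{equation}

\subsection{Arithmeticity}
By \cite[Chapter IX]{Mar91}, $\Gamma$ is commensurable with $\Gamma_0=\mathbf G(\mathcal O_{\mathsf F})$. Here $\mathsf F$ is totally real, and $\mathbf G$ is an $\mathsf F$-form of $\SL_4$ which is $G$ at one real place and compact at the others. The dichotomy of Theorem~\ref{main} descends from finite covers, so we assume $\Gamma\le\Gamma_0$.

\begin{lemma}\label{trace}
If $\gamma$ is conjugate to an element of $\Gamma_0$ and $|\tr\gamma-\tr\gamma^{-1}|\le c$, then $\tr\gamma=\tr\gamma^{-1}$.
\end{lemma}
\begin{proof}
The function $(\tr\gamma-\tr\gamma^{-1})^2$ is invariant under all automorphisms of $\SL_4$. It is therefore a regular function on $\mathbf G$ defined over $\mathsf F$. Its values on $\Gamma_0$ lie in a fixed fractional ideal and are bounded at the other real places. Take the norm.
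\end{proof}

\subsection{Height in the cusp}
If $\mathsf F\ne\mathbb Q$, then $X$ is compact and we set $\alpha=1$. Otherwise fix a $\Gamma_0$-invariant lattice $\g_\Z\subset\g$ closed under brackets. Let $\alpha_i(g\Gamma)$ be the largest reciprocal covolume of a rank $i$ subgroup of $\Ad(g)\g_\Z$. Put $\alpha_0=1$ and $\alpha=\max_{0\le i\le15}\alpha_i$.

\begin{lemma}\label{height}
\begin{enumerate}
\item A fixed compact subset of $G$ contains $O(\alpha(x))$ elements of $\Stab(x)$, and $\alpha(x)\ll\inj(x)^{-15}$.
\item For all $\tau\ge0$, we have $\E_z\alpha(a_\tau u_zx)^{1/16}\ll\alpha(x)^{1/16}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\mathsf F=\mathbb Q$. Let $x=g\Gamma$.

(1) Characteristic polynomials in the adjoint representation are integral, so elements of $\Stab(x)\cap B_c$ are unipotent. Their logarithms lie in $M^{-1}\Ad(g)\g_\Z$ for a fixed integer $M$, and this lattice has $O(\alpha(x))$ points in the unit ball. Conversely, a short vector $v\in\Ad(g)\g_\Z$ is nilpotent, and $e^{Mv}$ fixes $x$ for a suitable fixed $M$. Now apply Minkowski's theorem.

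(2) We follow \cite[\S5]{EMM98}. Put $\beta=1/16$, and let $v\in\wedge^i\g$ represent a subgroup of covolume at most $c$. Its Gram determinant for the Killing form is a small integer, hence zero. The $H$-invariant subspaces of $\g$ are sums of $\rr$ and simple ideals of $\h$, so they are nondegenerate. By compactness, the part of $v$ in the nontrivial $H$-subrepresentations has norm $\gg|v|$. Therefore $\sup_z|a_tu_zv|\gg e^t|v|$, by \cite[Lemma 5.1]{Sha96}. The weights of $\wedge^i\g$ lie in $[-6,6]$, so $z\mapsto a_tu_zv$ has degree at most $12$. By \eqref{remez}, $\E_z|a_tu_zv|^{-\beta}\ll e^{-\beta t}|v|^{-\beta}$.

Fix a large $t$ with $e^t\in\Z$. Either a subgroup realizing $\alpha_i(x)$ realizes $\alpha_i(a_tu_zx)$ for all $z\in[0,1]^2$, or a second primitive subgroup has covolume $O_t(1/\alpha_i(x))$. In the latter case their sum and intersection give $\alpha_i^2\ll_t\alpha_{i-j}\alpha_{i+j}$ at $x$ for some $j\ge1$. Thus
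\[
\E_z\alpha_i(a_tu_zx)^\beta\le Ce^{-\beta t}\alpha_i(x)^\beta+C_t\bigl(1+\max_{j\ge1}(\alpha_{i-j}(x)\alpha_{i+j}(x))^{\beta/2}\bigr).
\]
For small $\theta$, the function $\Phi=\sum_i\theta^{i(15-i)}\alpha_i^\beta$ then satisfies $\E_z\Phi(a_tu_zx)\le2Ce^{-\beta t}\Phi(x)+O_t(1)$. Also $\Phi(u_zx)\asymp\Phi(x)$ for $z\in[0,1]^2$, uniformly in $\theta$. So the average of $\Phi(a_tu_zx)$ over the grid $e^{-t}\Z^2\cap[0,1)^2$ is at most $\frac12\Phi(x)+O_t(1)$. Iterating this proves (2).
\end{proof}

\part{Closing lemma and separation of sheets}

Fix $x_0\in X$, a large $\tau$, and $0\le\delta\le\eta\le c$. Put $x_z=a_\tau u_zx_0$ and
\[
N_\delta(z)=\eta^{-6}\,\E_{z'}\#\{k\in B_{3\delta}B^H_{2\eta}:kx_z=x_{z'}\},\qquad
\cN(\delta)=\bigl(\E_zN_\delta(z)^{1/17}\bigr)^{17}.
\]
One may think of $1/\cN(\delta)$ as the number of $\delta$-separated sheets occupied by the points $x_z$. This part is devoted to the following estimate.

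\begin{theorem}\label{closing}
Let $R$ be large, $R^3\le e^\tau\le2R^3$, $\eta=R^{-1/9}$ and $L\ge R^{10}/2$. One of the following holds.
\begin{enumerate}
\item $\cN(\delta)\ll\alpha(x_0)R^{-1}(1+\delta L^2)$ for all $0<\delta\le\eta$.
\item There is $w\in\rr$ with $|w|\le R^{13/9}(e^\tau L)^{-2}$ such that $He^wx_0$ is periodic of volume at most $R$.
\end{enumerate}
\end{theorem}

Each $k$ counted in $N_\delta(z)$ gives a \emph{return}
\begin{equation}\label{return}
\gamma=u_{z'}^{-1}a_{-\tau}ka_\tau u_z\in\Stab(x_0).
\end{equation}
Let $\Sigma_\delta(z)$ be the set of these $\gamma$, and let $\Sigma_\delta$ be the union over $z\in[0,1]^2$. Call $\Sigma_\delta$ \emph{degenerate} if there is a matrix $A$ with $|A|=1$ such that $|\tr(A\gamma)|\le e^\tau$ for all $\gamma\in\Sigma_\delta$. Section~\ref{s:count} shows that a degenerate set of returns is small. Section~\ref{s:orbit} shows that a nondegenerate one comes from a periodic orbit, and Section~\ref{s:near} treats that case.

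\section{Counting returns}\label{s:count}

Fix $z$. For each $\gamma\in\Sigma_\delta(z)$ choose $z'$ and $k$ as in \eqref{return}. Write
\[
k=b\,e^{v}u_y^t,\qquad b\in\exp(\g_0\oplus\g_1\oplus\g_2),\quad v\in\rr_{-1}\oplus\rr_{-2},\quad y\in\R^2,
\]
with all factors near the identity. Since $v=0$ when $k\in H$, we have $|v|\ll\delta$.

\begin{lemma}\label{count}
We have $N_\delta(z)\ll\eta^{-4}e^{-2\tau}\#\Sigma_\delta(z)$. Given a square of side $e^{-\tau}$, the number of $\gamma\in\Sigma_\delta(z)$ with $y$ in that square is $O(\alpha(x_0)(1+\delta e^{4\tau}))$, and the number with $z'$ in that square is $O(\alpha(x_z))$. In particular,
\begin{equation}\label{trivial}
\cN(\delta)\ll\alpha(x_0)\eta^{-4}(1+\delta e^{4\tau}).
\end{equation}
\end{lemma}
\begin{proof}
If $(z',k)$ and $(z_1',k_1)$ give the same $\gamma$, then $k_1k^{-1}=u_{e^\tau(z_1'-z')}$. So $\gamma$ determines $z'$ up to $O(\eta e^{-\tau})$, which proves the first claim.

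Suppose $y=y_0+O(e^{-\tau})$. The element $a_{-\tau}ba_\tau$ is bounded. Moving the bounded factor $u^t_{e^\tau(y-y_0)}$ to the left gives $\gamma\in\mathcal C\,e^{v'}u^t_{e^\tau y_0}u_z$, with $\mathcal C$ a fixed compact set. Here $v'$ lies in the abelian algebra $\rr_{-1}\oplus\rr_{-2}$ and has components $O(\delta e^\tau)$ and $O(\delta e^{2\tau})$. So $\gamma$ lies in one of $O((1+\delta e^\tau)^2(1+\delta e^{2\tau}))=O(1+\delta e^{4\tau})$ right translates of a fixed compact set. Each contains $O(\alpha(x_0))$ elements of $\Stab(x_0)$.

Finally, suppose $\gamma,\gamma_1$ have $z_1'-z'=O(e^{-\tau})$. Then $k_1^{-1}u_{e^\tau(z_1'-z')}k$ is a bounded element of $\Stab(x_z)$, and it determines $\gamma_1^{-1}\gamma$.
\end{proof}

\begin{lemma}\label{degenerate}
If $\delta\le e^{-4\tau}$ and $\Sigma_\delta$ is degenerate, then $\cN(\delta)\ll\alpha(x_0)\eta^{-4}e^{-13\tau/27}$.
\end{lemma}
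\begin{proof}
By \eqref{return},
\[
\tr(A\gamma)=e^{2\tau}k_{41}(u_zAu_{z'}^{-1})_{14}+O(e^\tau),\qquad k_{41}=b_{44}(q(y)+O(\delta)).
\]
Put $\rho=e^{-\tau/2}$. Every return has $|q(y)|\ll\rho$ or $|(u_zAu_{z'}^{-1})_{14}|\ll\rho$. These conditions persist on squares of side $e^{-\tau}$. Let $m(z)$ be the measure of the set of $z'$ satisfying the second. Lemma~\ref{count} gives
\[
N_\delta(z)\ll\eta^{-4}\bigl(\alpha(x_0)\rho^{26/27}+\alpha(x_z)m(z)\bigr).
\]
By H\"older's inequality, Lemma~\ref{height} and \eqref{bilinear},
\[
\bigl(\E_z(\alpha(x_z)m(z))^{1/17}\bigr)^{17}\le\bigl(\E_z\alpha(x_z)^{1/16}\bigr)^{16}\,\E_zm(z)\ll\alpha(x_0)\rho^{26/27}.\qedhere
\]
\end{proof}

\section{From returns to a periodic orbit}\label{s:orbit}

\begin{lemma}\label{orbit}
Suppose that $\delta e^{6\tau}$ is sufficiently small and $\Sigma_\delta$ is nondegenerate. Then there is $w\in\rr$ with $|w|\ll\delta e^\tau$ such that $He^wx_0$ is periodic and $e^w\Sigma_\delta e^{-w}\subset\SO(Q)$.
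\end{lemma}
\begin{proof}
By \eqref{return}, every return has $|\gamma^{\pm1}|\ll e^{2\tau}$ and $|\gamma^{-1}-\gamma^*|\ll\delta e^{2\tau}$. So a product $\pi$ of at most three returns has $\tr\pi^{-1}=\tr\pi^*+O(\delta e^{6\tau})$. Since $\tr\pi^*=\tr\pi$, Lemma~\ref{trace} gives
\begin{equation}\label{words}
\tr\pi^{-1}=\tr\pi.
\end{equation}

Nondegeneracy implies that $\Sigma_\delta$ contains a basis of $\mathrm{Mat}_4(\R)$. Let $\iota$ be the linear map that inverts each element of this basis. By \eqref{words} for two factors, $\iota$ preserves the form $\tr(AB)$. The same identity then shows that $\iota(\gamma)=\gamma^{-1}$ for every return. By \eqref{words} for three factors,
\[
\tr(\iota(\gamma_1\gamma_2)\gamma_3^{-1})=\tr(\gamma_1\gamma_2\gamma_3)=\tr(\gamma_2^{-1}\gamma_1^{-1}\gamma_3^{-1}).
\]
Hence $\iota$ is an anti-automorphism.

Nondegeneracy also says that a linear functional $\lambda$ has norm at most $e^{-\tau}\max_{\Sigma_\delta}|\lambda|$. Applying this to the entries of $\iota(A)-A^*$ gives $|\iota(A)-A^*|\ll\delta e^\tau|A|$. By the Skolem--Noether theorem, $\iota(A)=S^{-1}A^*S$ with $\det S=1$ and $S=I+O(\delta e^\tau)$. Thus $\gamma^*S\gamma=S$ for all returns. Since the returns span the matrix algebra, they preserve only one bilinear form up to scalars. So $S^*=\pm S$, and the sign is positive because $S$ is near $I$. Therefore $S=e^{2w}$ with $w\in\rr$, and $e^w\gamma e^{-w}\in\SO(Q)$.

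Write $x_0=g\Gamma$. Then $(e^wg)^{-1}\SO(Q)e^wg$ is the only special orthogonal group of a nondegenerate form on $\C^4$ that contains the subset $g^{-1}\Sigma_\delta g$ of $\Gamma$. The Galois action on $\mathbf G$ permutes such groups and fixes $\Gamma$. So this group is defined over $\mathsf F$, and the orbit is periodic by the theorem of Borel and Harish-Chandra.
\end{proof}

The same ideas give an isolation statement of the kind found in \cite{EMV09}.

\begin{lemma}\label{isolation}
There is $C_0$ with the following property. Let $R\ge2$ and $0\ne w\in\rr$. If $x$ and $e^wx$ lie on periodic orbits of volume at most $R$, then $|w|\ge(R\alpha(x))^{-C_0}$.
\end{lemma}
\begin{proof}
Let $x_0$ lie on such an orbit $Y$, and take $\delta=0$, $\eta=c$. Let $\rho$ be the density on $Y$ of the law of $hx_z$, with $h$ uniform in $B^H_\eta$. Then $\rho(hx_z)\ll N_0(z)$, so
\[
1=\|\rho\|_1\le R^{1/18}\|\rho\|_{18/17}\ll(R\,\cN(0))^{1/18}.
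\]
By Lemma~\ref{degenerate}, $\Sigma_0$ is nondegenerate when $e^\tau$ is a large multiple of $(R\alpha(x_0))^3$. Hence $H\cap\Stab(x_0)$ contains a spanning set of matrices of norm $\ll(R\alpha(x_0))^6$.

Suppose $|w|<(R\alpha(x))^{-C_0}$ with $C_0$ large. Let $\gamma_1$ and $\gamma_2$ run over these spanning sets for $x$ and $e^wx$, and put $\gamma=e^{-w}\gamma_2e^w\in\Stab(x)$. Lemma~\ref{trace}, applied to $\gamma\gamma_1$, gives $\tr(\gamma_1^*(\gamma^{-1}-\gamma^*))=0$. So $\gamma^{-1}=\gamma^*$, which means that $e^{2w}$ commutes with $\gamma_2$. Thus $e^{2w}$ is scalar, and $w=0$.
\end{proof}

\section{Returns near a periodic orbit}\label{s:near}

Let $Y$ be a periodic orbit in a congruence quotient, with its Riemannian volume. Let $\mathcal S$ be the sum of the $L^2(Y)$ norms of the $\h$-derivatives of order at most two. Then, with an absolute constant,
\begin{equation}\label{gapY}
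\Bigl|\int_YF_1(a_\tau x)F_2(x)\,dx-\frac1{\vol Y}\int_YF_1\int_YF_2\Bigr|\ll e^{-7\tau/18}\mathcal S(F_1)\mathcal S(F_2).
\end{equation}
Indeed, $Y$ is covered by a congruence quotient of $\SL_2(\R)^2$ or $\SL_2(\C)$ coming from a quaternion algebra. Each constituent of $L^2_0(Y)$ is nontrivial on some simple factor. By \cite{JL70,BB11}, on that factor it is tempered or complementary of parameter at most $7/64$. By \cite{Cow22}, the coefficients of $K$-finite unit vectors are then $O(e^{-(25/64-\epsilon)\tau})$ times the square roots of the dimensions of their $K$-spans. Summing over $K$-types costs two derivatives, and $25/64>7/18$.

\begin{lemma}\label{near}
Let $\eta\ge e^{-\tau}$, $w\in\rr$ and $\delta,|w|\le e^{-4\tau}$. Suppose that $Y=He^wx_0$ is periodic and $e^w\Sigma_\delta e^{-w}\subset\SO(Q)$. Then
\begin{align}
\cN(\delta)&\ll\vol(Y)^{-1}+\alpha(x_0)\eta^{-12}e^{-7\tau/9},\label{near1}\\
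\cN(\delta)&\ll\alpha(x_0)\eta^{-4}e^{-2\tau}(1+\delta/|w|)\qquad\text{if }w\ne0.\label{near2}
\end{align}
\end{lemma}
\begin{proof}
Put $x'=e^wx_0$, $x_z'=a_\tau u_zx'$ and
\begin{equation}\label{wz}
w_z=\Ad(a_\tau u_z)w=e^{2\tau}f_w(z)\n+O(e^\tau|w|).
\end{equation}
For $k$ as in \eqref{return}, the element $h=e^{w_{z'}}ke^{-w_z}$ lies in $\SO(Q)$ and is within $O(e^{-2\tau})$ of $k$. So $h\in B^H_{3\eta}$, and $hx_z'=x_{z'}'$.

For \eqref{near1} we may replace $Y$ by its image in $G/\Gamma_0$. This only adds coincidences $hx_z'=x_{z'}'$, and it changes the volume by a bounded factor. Let $\nu$ be the law of $x_z'$, and let $\chi=\eta^{-6}1_{B^H_{4\eta}}$. Expanding the square gives $\cN(\delta)\le\E_zN_\delta(z)\ll\|\chi*\nu\|_{L^2(Y)}^2$.

Let $\psi\ge0$ have $\|\psi\|_2=1$. The $\eta$-ball in $\exp(\h_0\oplus\h_{-1})$ is not expanded by $a_\tau$, so we may thicken $\{u_z\}$ on the left by this ball. We obtain
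\[
\langle\chi*\nu,\psi\rangle\ll\int_YF_1(a_\tau x)F_2(x)\,dx.
\]
Here $F_1$ is $\psi$ smoothed by a bump at scale $\asymp\eta$. The function $F_2$ is the push-forward under $h\mapsto hx'$ of a smooth bump of height $\eta^{-4}$ on the $O(\eta)$-neighbourhood of $\{u_z:z\in[0,1]^2\}$. We have
\[
\int F_1\ll\vol(Y)^{1/2},\quad\int F_2\ll1,\quad\mathcal S(F_1)^2\ll\eta^{-4},\quad\mathcal S(F_2)^2\ll\alpha(x_0)\eta^{-8}.
\]
Now \eqref{gapY} proves \eqref{near1}.

For \eqref{near2}, note that $k=e^{-w_{z'}}e^{\Ad(h)w_z}h$. By \eqref{bch}, $|\Ad(h)w_z-w_{z'}|\ll\delta$. Let $\lambda=\delta e^{-2\tau}/|w|$. By \eqref{wz}, the distance from $\Ad(h)\n$ to $\R\n$ is $\ll(e^{-\tau}+\lambda)|w|/|f_w(z)|$. The same bound holds for $|y|$, because $b$ preserves $\R\n$ and the last column of $\Ad(u_y^t)\n$ is $(1,y,q(y))^t$. Lemma~\ref{count} now gives
\[
N_\delta(z)\ll\alpha(x_0)\eta^{-4}(e^{-\tau}+\lambda)^2|w|^2|f_w(z)|^{-2}.
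\]
Since $2/17<1/4$, inequality \eqref{remez} yields \eqref{near2} when $\lambda\le1$. When $\lambda>1$, use \eqref{trivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closing}]
Put $\delta_0=R^{13/9}L^{-2}$, so that $\delta_0e^{6\tau}\ll R^{-5/9}$. For $\delta\ge\delta_0$, the bound in (1) follows from \eqref{trivial}, since $\eta^{-4}=R^{4/9}$.

Let $\delta\le\delta_0$. If $\Sigma_{\delta_0}$ is degenerate, Lemma~\ref{degenerate} gives $\cN(\delta)\le\cN(\delta_0)\ll\alpha(x_0)/R$. Otherwise Lemma~\ref{orbit} provides $w$ and $Y$ to which Lemma~\ref{near} applies. If $\vol(Y)>R$, then \eqref{near1} gives (1), because $\eta^{-12}e^{-7\tau/9}\le R^{-1}$. If $|w|>R^{13/9}(e^\tau L)^{-2}$, then \eqref{near2} gives (1). The remaining case is (2).
\end{proof}

\part{Regularity of the averaged test function}

In this part constants do not depend on $\Gamma$. Put $a=a_{\log2}$. For a function $f$ on $X$ let
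\[
\omega_f(\delta)=\sup_{b\in B_\delta}\|f(b\,\cdot)-f\|_{L^p(\mu_X)}.
\]

\begin{theorem}\label{regular}
Let $\int\phi\,d\mu_X=0$ and $\|\phi\|_{C^{1/2}}\le1$, and put $g_m(x)=\E_z\phi(a^mu_zx)$. For integers $m\ge0$ and $0<\delta\le1$,
\[
\|g_m\|_p\ll2^{-(1/9-\epsilon)m},\qquad
\omega_{g_m}(\delta)\ll(2^m/\delta)^\epsilon\,\delta^{1/2}(1+4^m\delta)^{-1/18}.
\]
\end{theorem}

We derive this from a linear statement. Let $V$ be $U$ or $UN$, with Lie algebra $\vv$. Put $\kappa_U=0$ and $\kappa_{UN}=2$. Let $\mathsf B$ be the set of $u_z$, or of $u_zn_y$, with all parameters in $[0,1]$. It is tiled by the sets $a^{-\ell}\mathsf Ba^\ell v$, with $v$ in a finite grid $\mathcal D_\ell\subset V$. We call these sets the \emph{tiles of level $\ell$}. Put $\sigma=\frac12-\epsilon$. For $F\in L^p(\g)$ and a subspace $\mathfrak s\subset\g$, set
\[
[F]_{\mathfrak s}^p=\int_{\mathfrak s}\|F(\cdot+w)-F\|_p^p\,|w|^{-p\sigma-\dim\mathfrak s}\,dw.
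\]

\begin{theorem}\label{linear}
For $\ell\ge1$ and functions $F_v\in L^p(\g)$, $v\in\mathcal D_\ell$,
\[
\bigl[\E_vF_v\circ\Ad(a^\ell v)\bigr]_\g^p\le C2^{-(\kappa_V-38\epsilon)\ell}\,\E_v[F_v]_\g^p+C_\ell\,\E_v[F_v]_\vv^p,
\]
where $C$ depends only on $\epsilon$.
\end{theorem}

\section{Proof of Theorem~\ref{regular} assuming Theorem~\ref{linear}}

For $f$ on $X$ put $\mathsf D^V_\ell f(x)=\E_{v\in\mathcal D_\ell}f(a^\ell vx)$, and define a strong and a weak norm by
\begin{align*}
\|f\|_*&=\|f\|_p+\Bigl(\int_0^1\omega_f(\delta)^p\delta^{-p\sigma-1}d\delta\Bigr)^{1/p},\\
\|f\|_V&=\|f\|_p+\sup_{w\in\vv,\,0<|w|\le1}|w|^{-1/2}\|f(e^w\cdot)-f\|_p.
\end{align*}
The next lemma is an inequality of Lasota--Yorke type.

\begin{lemma}\label{LY}
$\|\mathsf D_\ell^Vf\|_*^p\le C2^{-(\kappa_V-38\epsilon)\ell}\|f\|_*^p+C_\ell\|f\|_V^p$.
\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty(\g)$ have $\|\chi\|_p=1$ and support in $\{|w|\le r\}$, with $r\le c$. Put $F_x(w)=\chi(w)f(e^wx)$. We claim that, up to errors $O_\chi(\|f\|_p^p)$,
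\begin{equation}\label{transfer}
\int[F_x]_\g^p\,d\mu_X(x)\asymp\|f\|_*^p,\qquad\int[F_x]_\vv^p\,d\mu_X(x)\ll\|f\|_V^p+r^{p\sigma}\|f\|_*^p,
\end{equation}
with implied constants independent of $\chi$.

Increments by $w'$ with $|w'|>r$, and increments of $\chi$, go into the error. For $|w|,|w'|\le r$ we have $e^{w+w'}=be^w$ with $b\in B_{Cr|w'|}e^{w'}$. The map $w'\mapsto b$ is a diffeomorphism with Jacobian $\asymp1$. By invariance of $\mu_X$,
\[
\int|f(e^{w+w'}x)-f(e^wx)|^p\,d\mu_X(x)=\|f(b\,\cdot)-f\|_p^p.
\]
This gives the upper bounds. For the lower bound, use also $\omega_f(\delta)^p\ll\E_{b\in B_{2\delta}}\|f(b\,\cdot)-f\|_p^p$, which follows from the triangle inequality.

Now put $F_{x,v}(w)=\chi(\Ad(a^\ell v)^{-1}w)f(e^wa^\ell vx)$. Then
\[
\E_vF_{x,v}(\Ad(a^\ell v)w)=\chi(w)\,\mathsf D_\ell^Vf(e^wx).
\]
The new cutoffs have $L^p$ norm one and support of radius $O(4^\ell r)$. Apply Theorem~\ref{linear}, integrate over $x$, and use \eqref{transfer} on both sides with $r$ small in terms of $\ell$.
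\end{proof}

\begin{lemma}\label{weak}
$\|g_m\|_U\ll2^{-(1/9-\epsilon)m}$.
\end{lemma}
\begin{proof}
Let $\mathcal S_4$ be the $L^2$ Sobolev norm of order four along $\SO(4)$. Oh's bound \cite[Theorem 1.1]{Oh02}, summed over $\SO(4)$-types, gives for $f$ of mean zero
\[
|\langle f(g\,\cdot),f\rangle|\ll(|g||g^{-1}|)^{-1/2+\epsilon}\mathcal S_4(f)^2.
\]
Moreover $|u_z^{\pm1}|\gg(1+|z_1|)(1+|z_2|)$. Let $|\psi|\le1$ be supported in $[-1,2]^2$, and put $If=\int\psi(z)f(a^mu_z\cdot)\,dz$. Expanding the square gives $\|If\|_2\ll2^{-(1-\epsilon)m}\|\psi\|_1^{1/2}\mathcal S_4(f)$, after renaming $\epsilon$.

By smoothing at dyadic scales, write $\phi=\sum_{i\ge0}\phi_i$, where $\phi_i$ has mean zero, $\|\phi_i\|_\infty\ll2^{-i/2}$ and $\mathcal S_4(\phi_i)\ll2^{7i/2}$. Then
\[
\|I\phi_i\|_{18}\le\|I\phi_i\|_2^{1/9}\|I\phi_i\|_\infty^{8/9}\ll2^{-(1/9-\epsilon)m}\|\psi\|_1^{17/18}2^{-i/18}.
\]
Sum over $i$. Take for $\psi$ the indicator of $[0,1]^2$, and then its difference with a translate.
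\end{proof}

\begin{proof}[Proof of Theorem~\ref{regular}]
Lemma~\ref{weak} gives the first bound. Put $g_{m,j}(x)=\int_0^1g_m(n_{4^{-j}y}x)\,dy$. The tilings give
\[
g_{m+\ell}=\mathsf D^U_\ell g_m,\qquad g_{m+\ell,0}=\mathsf D^{UN}_\ell g_{m,0},\qquad g_{m+\ell,j+\ell}=\mathsf D^U_\ell g_{m,j}.
\]
Since $N$ commutes with $U$, both $\|g_{m,j}\|_U$ and $\|g_{m,0}\|_{UN}$ are $\ll\|g_m\|_U$. Choose $\ell$ with $C\le2^{\epsilon\ell}$, and iterate Lemma~\ref{LY} along these three recursions in turn. As $\kappa_{UN}/p=1/9$, we obtain for $0\le j\le m$
\[
\|g_m\|_*\ll2^{O(\epsilon m)},\qquad\|g_{m,j}\|_*\ll2^{-(m-j)/9+O(\epsilon m)}.
\]

We have $\omega_f(\delta)\ll\delta^\sigma\|f\|_*$, which settles the case $\delta\le4^{-m}$. Otherwise take $0\le j\le m$ with $4^{-j}\asymp\delta$. The function $g_{m,i-1}$ is an average of translates of $g_{m,i}$ by elements at distance $O(4^{-i})$ from the identity. Likewise $g_{m,m}$ is an average of translates of $g_m$ at distance $O(4^{-m})$. Hence
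\[
\omega_{g_m}(\delta)\ll\sum_{i=j}^m4^{-i\sigma}\|g_{m,i}\|_*+4^{-m\sigma}\|g_m\|_*\ll2^{O(\epsilon m)}2^{-j}2^{-(m-j)/9}.
\]
This is the second bound, after renaming $\epsilon$.
\end{proof}

\section{Preparation: decoupling for two surfaces}

We call the support of the Fourier transform the \emph{spectrum}. Suppose that functions $F_i$ have spectra in balls, and that each point lies in at most a proportion $\lambda$ of the doubled balls. Interpolation between $L^2$ and $L^\infty$ gives
\begin{equation}\label{flat}
\|\E_iF_i\|_t^t\ll\lambda\,\E_i\|F_i\|_t^t\qquad(2\le t<\infty).
\end{equation}

Let $\cV$ be $\mathcal P/\R$ or $(\partial\mathcal P)/\R$, where $\partial$ is a nonzero directional derivative. We identify $\cV$ with a space of polynomials vanishing at $0$. Its \emph{type} is the list $(d_1,\dots,d_k)$ of dimensions of its homogeneous parts. The two types are $(2,3,2,1)$ and $(2,2,1)$. Put $n_l=\sum_{i\le l}d_i$, $K_l=\sum_{i\le l}id_i$, $n=n_k$ and $K=K_k$. Thus $K=18$ or $K=9$. Let $\mathrm{ev}_z\in\cV^*$ be evaluation at $z$.

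\begin{proposition}\label{dec}
Let $\theta$ run over the closed dyadic squares of side $\delta$ in $[0,1]^2$. If $F_\theta\in L^p(\cV)$ has spectrum in a sufficiently small neighbourhood of $\{\mathrm{ev}_z:z\in\theta\}$, then
\[
\|\E_\theta F_\theta\|_p^p\ll_{\cV,\epsilon}\delta^{K-\epsilon}\,\E_\theta\|F_\theta\|_p^p.
\]
\end{proposition}

For $\mathcal P$ in signature $(2,2)$ this is due to Guo and Zorin-Kranich \cite{GZK20}, and the cubic case is due to Guo \cite{Guo17}. In signature $(3,1)$ the space $\mathcal P$ is not spanned by monomials, so we include a proof that covers all cases. It follows the method of Bourgain, Demeter and Guth \cite{BDG16}, as arranged in \cite{GZK20}.

\begin{proof}
We use induction on $k$, allowing $\cV$ to be a truncation by degree of one of the two spaces. Let $\mathcal U\subset\cV^*$ be the set of functionals whose degree $l$ part has norm at most $C^l$ for each $l$. The homothety from $[0,1]^2$ to a dyadic square $\theta$ induces an affine map of $\cV^*$. Let $\mathcal U_\theta$ be the image of $\mathcal U$. For large $C$, the set belonging to a smaller square lies in the interior of the set belonging to its parent. In particular, $\mathcal U_\theta$ is a neighbourhood of $\{\mathrm{ev}_z:z\in\theta\}$.

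For $F_\theta$ with spectrum in $\mathcal U_\theta$, write $F_S=\sum_{\theta\subset S}F_\theta$. Let $D(\delta)$ be the best constant in
\[
\Bigl\|\sum F_\theta\Bigr\|_K\le D(\delta)\,\Xi,\qquad\Xi=\delta^{-1}(\E_\theta\|F_\theta\|_K^K)^{1/K}.
\]
Put $\mu=\limsup_{\delta\to0}\log D(\delta)/\log(1/\delta)$. By interpolation with $L^\infty$, it is enough to show $\mu\le0$. For $k=1$ this is Plancherel's theorem. Let $k\ge2$ and suppose $\mu>0$.

\emph{Step 1: ranks.} For $l<k$, let $\pi_z^l$ send $f\in\cV$ to the terms of degrees $1,\dots,l$ of $f(z+\cdot)$. It has rank $n_l$. Let $0\ne W\subsetneq\cV$. We claim that either $\dim\pi_z^lW>\frac{n_l}n\dim W$ for generic $z$, or $\dim\pi_z^lW\ge\frac{n_l}n\dim W$ for all $z$.

An upper bound for the generic rank defines a closed subset of the complex Grassmannian, invariant under translations and dilations. By Borel's fixed point theorem, the smallest generic rank in each dimension is attained by a graded subspace closed under differentiation. For such a subspace of type $(w_1,w_2,\dots)$, the rank is $w_1+\dots+w_l$. Every cubic form in $\cV$ is divisible by $q$, so a nonzero one is not a cube. It follows that the proper subspaces have types among
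\[
(1),\ (2),\ (1,1),\ (2,1),\ (2,2),\ (2,3),\ (2,2,1),\ (2,3,1),\ (2,3,2).
\]
Inspection gives strict inequality, except for $(1,1)$ inside $(2,2)$. In that case $\dim W=2$ and $l=1$. Two independent binary quadratic forms have nonzero Jacobian. So if the generic rank is not $2$, then $W$ contains a linear form and the rank is at least $1$ everywhere. This proves the claim.

Call squares $S_1,\dots,S_M$ \emph{transverse} if no nonzero polynomial of degree at most $24$ has zeros in more than $M/100$ of them. Applying this to a minor of $\pi_z^l|_W$, we get
\begin{equation}\label{BL}
\dim W\le\frac n{n_lM}\sum_{i=1}^M\dim\pi^l_{z_i}W\qquad(W\subset\cV,\ z_i\in S_i).
\end{equation}
By \cite{BCCT08}, the corresponding Brascamp--Lieb constants are finite. Now \cite[Theorem 1.2]{BBFL18} and compactness give the following. If $\mathbb T_i$ is a finite family of $\rho$-neighbourhoods of translates of spaces $\ker\pi_z^l$ with $z\in S_i$, then
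\begin{equation}\label{kakeya}
\int_{|x|\le1}\prod_i\Bigl(\sum_{P\in\mathbb T_i}1_P\Bigr)^{\frac n{n_lM}}\ll\rho^{n-\epsilon}\prod_i(\#\mathbb T_i)^{\frac n{n_lM}}.
\end{equation}

\emph{Step 2: reduction to a transverse family.} Let $\Lambda$ be a large power of $2$. Let $\psi_x$ be the translate by $x$ of an $L^K$-normalized Schwartz bump at scale $\Lambda$, with spectrum in the ball of radius $1/\Lambda$. For squares $S$ of side $1/\Lambda$ put $c_S(x)=\|F_S\psi_x\|_K$.

Fix $x$ and discard the squares with $c_S<\Lambda^{-2}\max_{S'}c_{S'}$. As long as the remaining family is nonempty and not transverse, remove the squares meeting an offending curve. There are $O(\log\Lambda)$ removals, each of $O(\Lambda)$ squares. Applying \eqref{flat} to each removed family gives
\[
\Bigl\|\psi_x\sum F_\theta\Bigr\|_K\ll\Lambda^{1-2/K}\log\Lambda\,\Bigl(\sum_Sc_S^K\Bigr)^{1/K}+\Lambda^4\max_{\text{transverse}}\prod_ic_{S_i}^{1/M}.
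\]
By rescaling, the $L^K(dx)$ norm of the first term is $\ll\log\Lambda\cdot D(\Lambda\delta)\,\Xi$. Choose $\Lambda$ so that the coefficient of $D(\Lambda\delta)\,\Xi$ is at most $\Lambda^{\mu/2}$. Iterating, we find a transverse family for which $\|\prod_ic_{S_i}^{1/M}\|_K\ll\delta^{-\mu'}\Xi$ fails for every $\mu'<\mu$. Fix this family.

\emph{Step 3: inequalities between scales.} Let $\mathsf w_r(x)=r^{-n}(1+|x|/r)^{-100}$, rescaled to have integral one. For $2\le t\le K$ and small $0<\beta\le\varrho$, consider
\[
\delta^{-\beta}\Bigl\|\prod_i\bigl(\E_{S\subset S_i}|F_S|^t*\mathsf w_{\delta^{-\varrho}}\bigr)^{1/(tM)}\Bigr\|_K,
\]
where $S$ runs over dyadic squares of side $\asymp\delta^\beta$. Let $\mathsf a(t,\beta,\varrho)$ be the infimum of those $\mathsf a$ for which this is always $\ll\delta^{-\mathsf a}\Xi$. Put $t_l=Kn_l/n$. For each of our types, $K_l<t_l<K_{l+1}$ when $l<k$. We have:
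\begin{itemize}
\item[(i)] $\mu-O(\varrho)\le\mathsf a(t,\beta,\varrho)\le\mu(1-\beta)$;
\item[(ii)] $\mathsf a$ is nondecreasing in $t$ and convex in $1/t$;
\item[(iii)] $\mathsf a(K_l,\beta,\varrho)\le\mathsf a(K_l,\varrho/l,\varrho)$ for $l<k$ and $\beta\le\varrho/l$;
\item[(iv)] $\mathsf a(t_l,\beta,l\beta)\le\mathsf a(t_l,\beta,(l+1)\beta)$ for $l<k$.
\end{itemize}

In (i), the upper bound is H\"older's inequality followed by rescaling. The lower bound follows from Step~2, since Bernstein's inequality gives $c_{S_i}^t\ll\delta^{-O(\varrho)}\E_{S\subset S_i}|F_S|^t*\mathsf w_{\delta^{-\varrho}}$. Item (ii) is H\"older's inequality.

For (iii), multiply by a Schwartz function with spectrum in the ball of radius $c\delta^\varrho$. On the cosets of $\cV_{\le l}$, the spectra for squares of side $\delta^{\varrho/l}$ stay in their sets $\mathcal U_S$, by strict nesting. Apply the rescaled induction hypothesis on these cosets. Then average over translates of the Schwartz function against $\mathsf w_{\delta^{-\varrho}}$.

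For (iv), put $\rho=\delta^\beta$ and take $z\in S$. For $\xi\in\mathcal U_S$ we have $(\xi-\mathrm{ev}_z)(f)=O(\rho|f|)$, which improves to $O(\rho^{l+1}|f|)$ for $f\in\ker\pi_z^l$. So $\Phi_S=|F_S|^{t_l}*\mathsf w_{\rho^{-l}}$ is essentially constant on plates $P$ of length $\rho^{-l-1}$ along $\ker\pi_z^l$ and thickness $\rho^{-l}$. Precisely, for a tiling of a ball $B(x,\rho^{-l-1})$ by such plates,
\[
\rho^{n_l}\sum_P\sup_P\Phi_S\ll|F_S|^{t_l}*\mathsf w_{\rho^{-l-1}}(x).
\]
Apply \eqref{kakeya} on this ball, with multiplicities proportional to $\sup_P\Phi_S$, and integrate in $x$. Since $K/t_l=n/n_l$, this gives (iv).

\emph{Step 4: conclusion.} Define
\[
Y_l=\liminf_{\varrho\to0}\frac{\mu-\mathsf a(K_l,\varrho/l,\varrho)}\varrho,
\]
and define $X_l$ in the same way with $t_l$ in place of $K_l$. By (i) these numbers are finite, and $Y_k\ge\mu/k$. Put $e_l=K_l^{-1}-t_l^{-1}$, $s_0=0$ and $s_l=(Y_l-Y_{l+1})/(K_l^{-1}-K_{l+1}^{-1})$.

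Use (iv), interpolate $t_l$ between $K_l$ and $K_{l+1}$, and use (iii). This gives $X_l\ge\frac{l+1}l(Y_l-s_le_l)$. Interpolating $K_l$ between $K_{l-1}$ and $t_l$ and using (iii) gives $X_l\le Y_l-s_{l-1}e_l$. For $l=1$ this last inequality is monotonicity. Hence
\[
Y_l\le e_l\bigl((l+1)s_l-ls_{l-1}\bigr)\qquad(1\le l<k).
\]
Multiply by $n_l$ and sum by parts, noting that $n_le_l=n_l/K_l-n/K$ vanishes for $l=k$. With $m_l=(l+1)n_l-K_l=n_1+\dots+n_l$, we get
\[
\sum_{l<k}n_lY_l\le\sum_{l<k}m_l(Y_l-Y_{l+1})=\sum_{l<k}n_lY_l-m_{k-1}Y_k.
\]
Thus $Y_k\le0$, which contradicts $\mu>0$.
\end{proof}

\section{Proof of Theorem~\ref{linear}}

For $\xi\in\g^*$ write $\xi\cdot g=\xi\circ\Ad(g)$. If $F$ has spectrum in $\Omega$, then $F\circ\Ad(g)$ has spectrum in $\Omega\cdot g$ and the same $L^p$ norm.

\begin{lemma}\label{gain}
Let $0\ne\zeta\in\g_j^*$ vanish on $\vv$. There are $\ell_0\ge1$ and a neighbourhood $\mathcal O$ of $\zeta$ with the following property. If $\theta$ runs over the tiles of level $\ell_0$, and $F_\theta$ has spectrum in $\mathcal O\cdot\theta$, then
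\[
\|\E_\theta F_\theta\|_p^p\le2^{-(9j+\kappa_V-\epsilon)\ell_0}\,\E_\theta\|F_\theta\|_p^p.
\]
\end{lemma}
\begin{proof}
Say that we \emph{gain} $\gamma$ if, for every $\epsilon$ and $\ell_0$, the inequality holds with the factor $O_{\zeta,\epsilon}(2^{-(\gamma-\epsilon)\ell_0})$ once $\mathcal O$ is small enough. It suffices to gain $9j+\kappa_V$. By Fubini's theorem, we may work on the cosets of any subspace of $\g$, restricting the spectra to that subspace. The triangle inequality gains $0$, which leaves three cases.

\emph{Case $j=2$.} Then $V=U$, and $\zeta(\Ad(u_z)w)$ is a fixed nonzero multiple of $f_w(z)$ for $w\in\rr$. Proposition~\ref{dec} gains $18$.

\emph{Case $j=1$.} Now $\zeta$ vanishes on $\h$, and $\zeta(w)=\partial f_w(0)$ on $\rr$ for some $\partial\ne0$. We have $[\n,\rr]\subset\h$ and $[\n,[\n,\g]]\subset\g_2$. Therefore
\[
\zeta(\Ad(u_zn_y)w)=\begin{cases}\partial f_w(z),&w\in\rr,\\ y\,\zeta([\n,w]),&w\in\h_{-1}.\end{cases}
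\]
By the first line, Proposition~\ref{dec} gains $9$ from the average over $z$. If $V=UN$, we then average over the $4^{\ell_0}$ intervals in $y$. Since $[\n,\h_{-1}]=\rr_1$, the second line and \eqref{flat} gain $2$ more.

\emph{Case $j=0$, $V=UN$.} Write $\zeta=\tr(Z\,\cdot)$ with $Z=\diag(\lambda,B,\lambda')$ nonzero and traceless, where $B$ is a $2\times2$ block. If the orbit $\zeta\cdot V$ has dimension at least two, group the tiles into cubes of side $2^{-\ell_0}$. Then \eqref{flat} gains $2$.

Otherwise the centralizer of $Z$ in $\vv$ is graded of dimension at least two. Now $\n$ commutes with $Z$ exactly when $\lambda=\lambda'$, and $u_z$ does so exactly when $z^tB=\lambda z^t$ and $BJz=\lambda'Jz$. The latter cannot hold for all $z$, because $Z$ is not scalar. So $\lambda=\lambda'$, and $(B-\lambda)J$ has rank one with equal left and right kernels. Thus $z^t(B-\lambda)Jz=\pm\mathsf l(z)^2$ for a linear form $\mathsf l\ne0$. The first row of $u_z^{-1}Zu_z$ contains nonzero multiples of $\mathsf l(z)$ and $\mathsf l(z)^2$. Group the tiles according to the value of $\mathsf l$ at scale $2^{-\ell_0}$. For $\delta$-arcs of the parabola, decoupling \cite{BD15} gives $\|\E F_i\|_6^6\ll\delta^{3-\epsilon}\E\|F_i\|_6^6$. Interpolating with $L^\infty$, we gain $3$.
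\end{proof}

To iterate the lemma we freeze the direction of the frequency, as in the treatment of cones by Pramanik and Seeger \cite{PS07}.

\begin{proof}[Proof of Theorem~\ref{linear}]
By compactness there is $\varkappa>0$ such that, for all unit $\zeta$ as in Lemma~\ref{gain}, we may take $\mathcal O$ to be the $\varkappa$-ball about $\zeta$ and $\ell_0=O(1)$. The lemma also holds for every dilate of $\mathcal O$. We may assume that $\ell$ is large. Recall that $[F]_\g^p\asymp\sum_\lambda\lambda^{p\sigma}\|F_\lambda\|_p^p$, where $F_\lambda$ is the Littlewood--Paley piece at $|\xi|\asymp\lambda$. The same holds for $[F]_\vv$, using the frequency along $\vv$ only.

Write $\xi=\xi_\vv+\sum_j\xi_j$ with $\xi_\vv\in\vv^*$ and $\xi_j\in\g_j^*\cap\vv^\perp$. In each shell, smoothly cut off the region $|\xi_\vv|\gg2^{-6\ell}\lambda$. Its total contribution is $O_\ell(\E_v[F_v]_\vv^p)$.

On the rest of the shell, use a smooth partition of unity in each variable $\xi_j$. It consists of one ball of radius $\asymp2^{-6\ell}\lambda$ about $0$, and $O(\ell)$ balls whose radii are $c\varkappa$ times the norms of their centres. The products give $O(\ell^5)$ multipliers with kernels bounded in $L^1$. Fix one, with support $\Omega$ and centres $\zeta_j$, and put $\lambda_i=\max_j2^{ij}|\zeta_j|$.

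Apart from $O(1)$ values of $i\in[0,\ell]$, one term of this maximum exceeds the others by a factor $(c\varkappa)^{-1}$. For given $j$, the values of $i$ where the $j$th term dominates in this way form an interval. For such $i$, the set $\lambda_i^{-1}\Omega\cdot a^i$ lies in the $\varkappa$-ball about $\zeta_j/|\zeta_j|$.

The average over $\mathcal D_\ell$ is a composition of $\ell$ averages over $\mathcal D_1$. After $i$ of them, our piece has spectrum in $\Omega\cdot a^i\mathsf B$. The next $\ell_0$ steps average functions with spectra in $\Omega\cdot a^{i+\ell_0}\theta$, where $\theta$ runs over the tiles of level $\ell_0$. Apply Lemma~\ref{gain} along each of the intervals above, and the triangle inequality at the $O(1)$ remaining steps. On the $j$th interval $\lambda_{i+1}=2^j\lambda_i$. So the resulting piece $\bar F_\Omega$ satisfies
\[
\|\bar F_\Omega\|_p^p\ll2^{-(\kappa_V-\epsilon)\ell}(\lambda/\lambda_\ell)^9\,\E_v\|(F_v)_\lambda\|_p^p.
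\]
Its spectrum lies where $|\xi|\asymp\lambda_\ell$, and $4^{-\ell}\ll\lambda_\ell/\lambda\ll4^\ell$. Since $p\sigma=9-18\epsilon$,
\[
\lambda_\ell^{p\sigma}\|\bar F_\Omega\|_p^p\ll2^{-(\kappa_V-37\epsilon)\ell}\lambda^{p\sigma}\,\E_v\|(F_v)_\lambda\|_p^p.
\]
Each shell meets the spectra of $O(\ell^6)$ pieces. Summing therefore costs only a power of $\ell$.
\end{proof}

\part{Proof of the equidistribution theorem}

\section{From regularity and separation to equidistribution}

\begin{proposition}\label{lossy}
Let $R$ be large, $T\ge R^{13}$ and $x_0\in X$. Either
\[
\Delta_T(\phi,x_0)\ll T^\epsilon(\alpha(x_0)/R)^{1/18}\|\phi\|_{C^{1/2}}\quad\text{for all }\phi,
\]
or there is $w\in\rr$ with $|w|\le R^{13/9}T^{-2}$ such that $He^wx_0$ is periodic of volume at most $R$.
\end{proposition}
\begin{proof}
Assume $\int\phi\,d\mu_X=0$ and $\|\phi\|_{C^{1/2}}\le1$. Write $T=e^\tau L$ with $L=2^m$ and $R^3\le e^\tau<2R^3$. Put $\eta=R^{-1/9}$ and $g=g_m$. We may assume alternative (1) of Theorem~\ref{closing}. A change of variables gives
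\begin{equation}\label{folner}
\E_z\phi(a_{\log T}u_zx_0)=\E_z\E_{z'}\phi(a_{\log L}u_{z'}x_z)+O(e^{-\tau}),
\end{equation}
and the main term is $\E_zg(x_z)$.

For $h\in B_\eta^H$ we have $u_zh=bu_{z'}$, where $b\in\exp(\h_0\oplus\h_{-1})$ is within $O(\eta)$ of the identity. The map $z\mapsto z'$ is within $O(\eta)$ of the identity in $C^1$. As $a^m$ does not expand $b$, we get $|g(hx)-g(x)|\ll\eta^{1/2}=R^{-1/18}$. So it suffices to bound $\nu(g)$, where $\nu$ is the law of $hx_z$ with $h$ uniform in $B_\eta^H$.

For $\delta\le\eta$ put $S_\delta f(x)=\E_{b\in B_\delta}f(bx)$. Then $\nu(S_\delta f)=\int f\rho_\delta\,d\mu_X$, where $\rho_\delta$ is the density of $bhx_z$. The law of $bh$ in $G$ has density $\ll\delta^{-9}\eta^{-6}$. Also $B^H_\eta B_{2\delta}B^H_\eta\subset B_{3\delta}B^H_{2\eta}$. Therefore $\rho_\delta(bhx_z)\ll\delta^{-9}N_\delta(z)$. Since $\int\rho_\delta^{18/17}d\mu_X=\E\,\rho_\delta(bhx_z)^{1/17}$, we have
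\begin{equation}\label{density}
\|\rho_\delta\|_{18/17}\ll\delta^{-1/2}\cN(\delta)^{1/18}.
\end{equation}

Let $O_\delta(x)=\E_{b\in B_{3\delta}}|g(bx)-g(x)|$. Then $|S_\delta g-S_{2\delta}g|\ll S_\delta O_\delta$ and $\|O_\delta\|_p\le\omega_g(3\delta)$. By Theorems~\ref{closing} and~\ref{regular},
\[
|\nu(S_\delta g-S_{2\delta}g)|\ll(L/\delta)^\epsilon\Bigl(\frac{\cN(\delta)}{1+\delta L^2}\Bigr)^{1/18}\ll(L/\delta)^\epsilon\Bigl(\frac{\alpha(x_0)}R\Bigr)^{1/18}.
\]
Sum this over $\delta=2^{-i}\eta$, $i\ge1$, down to $\delta\asymp T^{-3}$. At the last scale $|g-S_\delta g|\ll(L^2\delta)^{1/2}\ll T^{-1/2}$. At the first scale, \eqref{trivial} and \eqref{density} give
\[
|\nu(S_\eta g)|\le\|g\|_p\|\rho_\eta\|_{18/17}\ll L^\epsilon\bigl(\alpha(x_0)\eta^{-12}e^{4\tau}L^{-2}\bigr)^{1/18}\ll L^\epsilon(\alpha(x_0)/R)^{1/18}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}}

It remains to replace $T^\epsilon$ by $R^\epsilon$. We do this by starting afresh at a later time.

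\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that alternative (2) fails. We show that
\begin{equation}\label{goal}
\Delta_T(\phi,x_0)\ll\alpha(x_0)^{1/18}R^{-1/18+\epsilon}\qquad\text{when }\|\phi\|_{C^{1/2}}\le1.
\end{equation}
By Lemma~\ref{height}, this is (1) for $s=\frac12$. For $s<\frac12$, smooth $\phi$ at scale $\eta=R^{-1/9}$. This changes $\phi$ by $O(\eta^s\|\phi\|_{C^s})$ and gives a function with $C^{1/2}$ norm $O(\eta^{s-1/2}\|\phi\|_{C^s})$. So \eqref{goal} implies (1) in general.

After doubling $R$ as often as possible, we may assume that $T<(2R)^{13}$ or that alternative (2) holds for $2R$. We may also assume that $R$ is large and $\alpha(x_0)\le R$. Fix a large constant $B$. If $T\le R^{B+1}$, Proposition~\ref{lossy} gives \eqref{goal}.

Let $T>R^{B+1}$. Then there is $w\in\rr$ with $|w|\ll R^2T^{-2}$ such that $Y=He^wx_0$ is periodic of volume at most $2R$. Since (2) fails for $R$, we have $\vol(Y)>R$ or $|w|>R^2T^{-2}$. Put $L=R^B$ and $e^\tau=T/L$. Define $x_z$ as before, and $w_z$ by \eqref{wz}. Then $e^{w_z}x_z\in Y$ and $e^{2\tau}|f_w(z)|\le|w_z|\ll R^2L^{-2}$.

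Call $z$ \emph{bad} if $\alpha(x_z)>R^2$, or if $\vol(Y)\le R$ and $|w_z|\le R^{13/9}L^{-2}$. The second condition forces $|f_w(z)|\le R^{-5/9}|w|$. By Lemma~\ref{height} and \eqref{remez}, the bad set has measure $\ll R^{-1/16}$.

Suppose that $z$ is not bad and that the second alternative of Proposition~\ref{lossy} holds for $(x_z,R,L)$, with a vector $w'$. Then $|w'-w_z|\ll R^{2-2B}$. For large $B$, Lemma~\ref{isolation} and \eqref{bch} force $w'=w_z$. This makes $z$ bad, a contradiction. So the first alternative holds at $x_z$. By \eqref{folner} and Lemma~\ref{height},
\[
\Delta_T(\phi,x_0)\ll R^{B\epsilon-1/18}\,\E_z\alpha(x_z)^{1/18}+R^{-1/16}\ll\alpha(x_0)^{1/18}R^{B\epsilon-1/18}.
\]
This is \eqref{goal}, after renaming $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tower}]
Take $\Gamma_0=\SL_4(\Z)$. The height $\alpha$ is a function on $G/\Gamma_0$, and stabilizers only shrink in a cover. Inequality \eqref{gapY} holds on $Y$ itself, so there is no need to project $Y$ in Lemma~\ref{near}. Hence the constants in Part~1 do not depend on $\Gamma$, and neither do those in Part~2. The only change is that the density $\rho_\delta$ with respect to $\mu_X$ acquires a factor $I$. This multiplies \eqref{density} by $I^{1/18}$.
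\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Lemma~\ref{isolation} passes from a finite cover to $X$, with constants depending on $X$.

(1) If $Hg\Gamma$ is periodic, so is $Hg\gamma\Gamma$ for every $\gamma\in\mathbf G(\mathsf F)$. Hence periodic points are dense. By Lemma~\ref{isolation}, a fixed ball contains points $x_0$ on periodic orbits $Y$ of arbitrarily large volume. Put $R=\vol(Y)/2$. By the same lemma, alternative (2) fails for large $T$. The $\delta$-neighbourhood of $Y$ has measure $\ll R\delta^9$, which is at most $\frac12$ for $\delta=cR^{-1/9}$. The function $\phi=\min(d_X(\cdot,Y),\delta)^s$ vanishes on $Y$ and has integral at least $\delta^s/2$.

(2) Fix a periodic orbit $Y$ and $x\in Y$. Put $x_T=e^wx$, with $w\in\rr$ and $|w|=cT^{-2}$. All points $a_{\log T}u_zx_T$ with $z\in[0,1]^2$ lie within $O(c)$ of $Y$. Take $\phi\ge0$, not identically zero, supported away from this neighbourhood. The claim about distances follows from Lemma~\ref{isolation} and \eqref{bch}.
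\end{proof}

\end{document}
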